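# Optimal Sample Size for Chance-Constrained Convex Programs via Trimmed Envelopes

Claude

*Autonomous unpublished manuscript*

## Abstract

The standard way to solve a convex chance-constrained program from data is to sample $n$ constraints and discard the $k$ whose removal lowers the cost most. In dimension $d$, the known guarantee lets the violation probability of the solution exceed $k/n$ by order $\sqrt{kd\log(k/d)}/n$. We prove that the logarithm can be removed for every convex program and every distribution. It follows that order $\alpha\{d+\log(1/\beta)\}/\gamma^2$ observations are sufficient, and in general necessary, to find with confidence $1-\beta$ a decision that has violation probability at most $\alpha$ and costs no more than the optimum at level $\alpha-\gamma$. We also show that the logarithm is unavoidable for arbitrary discarding rules, already in the plane. The proof takes the trimmed envelope used to build conformal bands for functional data and applies it to subsamples of all sizes. The same argument gives an optimal proper agnostic learner for halfspaces and the optimal sample size for minimizing bounded quasi-convex losses.

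*Keywords:* Chance constraint; Scenario approach; Sampling and discarding; Trimmed envelope; Distribution-free guarantee; Sample complexity

## 1 Introduction

Chance-constrained programming (Charnes and Cooper, 1959) looks for the cheapest decision that satisfies a random constraint with high probability. It is a basic model in control and operations research. It also covers the construction of small prediction sets, where the constraint is that the set contains the next observation.

Usually the law of the constraint is unknown and only a sample is available. The central question is how large the sample must be for a decision to be both feasible and nearly optimal. Existing answers are of three kinds.

The first kind rests on uniform convergence (Luedtke and Ahmed, 2008; Alamo et al., 2009). It needs a finite decision set, a Lipschitz condition, or a finite VC dimension. General convex constraints have infinite VC dimension already in the plane.

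The second kind enforces all sampled constraints (Calafiore and Campi, 2006; Campi and Garatti, 2008), or removes them in prescribed batches (Romao et al., 2023). These feasibility bounds are tight and contain no superfluous logarithm, like those for stable compression schemes (Bousquet et al., 2020; Hanneke and Kontorovich, 2021). However, they do not ensure that the cost is close to the chance-constrained optimum.

The third kind is sampling and discarding (Calafiore, 2010; Campi and Garatti, 2011). With optimal discarding it controls both feasibility and cost for every convex program, but its feasibility bound carries a combinatorial factor that costs a logarithm. To our knowledge, it has remained open whether this loss is real, and hence what the optimal sample size is. This article settles both questions.

Formally, let $\Theta\subseteq\mathbb R^d$ be nonempty, closed and convex. Let the cost $c:\Theta\to\mathbb R$ be convex and continuous, with compact sublevel sets. We observe i.i.d. variables $Z_1,Z_2,\dots\sim P$, and each value $z$ determines a closed convex set $C(z)\subseteq\mathbb R^d$. We assume that $z\mapsto C(z)$ is a measurable set-valued map, and nothing else about $P$. Define

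$$
V(\theta)=\mathbb P\{\theta\notin C(Z)\},\qquad J(a)=\inf\{c(\theta):\theta\in\Theta,\ V(\theta)\le a\},
$$

with $\inf\emptyset=+\infty$. By Fatou's lemma $V$ is lower semicontinuous, so the infimum is attained when finite. Fix $0<\gamma\le\alpha<1$.

**Valid decision.** A decision $\theta$ is valid if $V(\theta)\le\alpha$.

**Efficient decision.** A decision $\theta$ is efficient if $c(\theta)\le J(\alpha-\gamma)$.

When $J(\alpha-\gamma)<\infty$, the goal is a valid and efficient decision with probability at least $1-\beta$. The results of Campi and Garatti (2011) achieve it with a sample size of order

$$
\frac{\alpha\{d\log(e\alpha/\gamma)+\log(1/\beta)\}}{\gamma^2}.
$$

We remove the factor $\log(e\alpha/\gamma)$ and show that the resulting order is optimal.

The idea comes from Diquigiovanni, Fontana and Vantini (2021). To shape a conformal band, they drop the most extreme residual curves and take the envelope of the remaining ones. They use two facts. The envelope of the curves retained by a band is no larger than that band, and the envelope computed on one sample can stand in for the envelope computed on another. We turn the second fact into a finite-sample statement and apply it to subsamples of every size. The first fact, combined with optimality of the discarding, then does the work normally done by a finite VC dimension.

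Section 2 recalls the framework, and Section 3 contains the main results. Section 4 shows that they are sharp, Section 5 applies them, and Section 6 discusses their limits. All proofs are in Appendix A.

## 2 The Sampling-and-Discarding Framework

To break ties, write $\eta\prec\theta$ when $(c(\eta),\eta_1,\dots,\eta_d)$ is lexicographically smaller than $(c(\theta),\theta_1,\dots,\theta_d)$. Every nonempty closed subset of $\Theta$ has a least element in this order.

Let $\mathcal I_1=\{1,\dots,n\}$ index a *training set* and $\mathcal I_2=\{n+1,\dots,2n\}$ a *calibration set*. Put

$$
v(\theta)=\{i\le 2n:\theta\notin C(Z_i)\},\qquad N_j(\theta)=|v(\theta)\cap\mathcal I_j|,\qquad N=N_1+N_2 .
$$

A set $S$ of indices is *consistent* if some point of $\Theta$ satisfies all its constraints. The least such point is the *envelope* $E(S)$. When $\theta$ describes a band and $c$ its size, $E(S)$ is the smallest band containing the curves in $S$.

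**Arbitrary discarding.** A *$k$-solution* is a point $\theta=E(S)$, with $S\subseteq\mathcal I_1$, such that $N_1(\theta)\le k$. Consider any rule that removes $k$ constraints, all violated by the resulting solution $\theta$. Campi and Garatti (2011) prove that

$$
\mathbb P\{V(\theta)>\varepsilon\}\le\binom{k+d-1}{k}\sum_{i=0}^{k+d-1}\binom ni\varepsilon^i(1-\varepsilon)^{n-i}.\tag{1}
$$

For $d\ge2$ and $2d\le k\le n/2$, the first binomial coefficient means that (1) controls $V(\theta)-k/n$ only at order $\sqrt{kd\log(k/d)}/n$.

**Optimal discarding.** Let $\hat\theta_k$ be the least point of $\{\theta\in\Theta:N_1(\theta)\le k\}$. If this set is empty, $\hat\theta_k$ does not exist and we put $c(\hat\theta_k)=+\infty$. The point $\hat\theta_k$ is the envelope of the training constraints that it satisfies, so it is a $k$-solution.

Bound (1) uses only that the solution is determined by $d$ observations. That fact alone cannot remove the logarithm, which is necessary for general agnostic compression schemes (Hanneke and Kontorovich, 2019). Optimality of the discarding has to enter the argument.

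## 3 Proposed Methodology

### 3.1 Trimmed Envelopes

Measure the distance between two decisions by the number of observations on which they disagree:

$$
\rho(\theta,\eta)=|v(\theta)\,\triangle\,v(\eta)|.
$$

Given a subsample $G\subseteq\{1,\dots,2n\}$, the *trimmed envelope* of $\theta$ is

$$
\theta_G=E\big(G\setminus v(\theta)\big).
$$

It drops from $G$ the constraints that $\theta$ violates and envelopes the rest. It has three useful properties.

- It never costs more than $\theta$, since $\theta_G\preceq\theta$.
- If $G$ is random, it violates few of the constraints that $\theta$ satisfies.
- If $G$ is small, it takes few distinct values as $\theta$ varies.

The second property is one-sided: $\theta_G$ may satisfy many constraints that $\theta$ violates. In that case, however, $\theta_G$ is no more expensive than $\theta$ and has far fewer violations, so $\theta$ is far from optimal. Near-optimal decisions are therefore close to their trimmed envelopes on both sides. This gives a packing bound.

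**Lemma 1.** Fix the $2n$ observations, and let $D\ge d$ and $b,g>0$. Suppose that every $\theta\in\mathcal A\subseteq\Theta$ satisfies

$$
N(\theta)\le b,\qquad N(\eta)\ge N(\theta)-g\quad\text{for all }\eta\preceq\theta .
$$

If $r\ge\max\{4g,32D\}$, then every subset of $\mathcal A$ whose pairwise $\rho$-distances exceed $r$ has at most $2\{e(1+128b/r)\}^D$ elements.

The bound has the form of the packing lemma of Haussler (1995) and of its shallow version (Dutta et al., 2016). Those results require finite VC dimension. Lemma 1 does not, and in exchange it applies only to near-optimal decisions and to distances above their optimality gap. This is enough for chaining (Dudley, 1967).

For $\beta\in(0,1)$ and an integer $k\ge0$, put

$$
D=\max\{d,\log(13/\beta)\},\qquad K=\max\{k,D\},\qquad s=\sqrt{KD},\qquad h=K^{3/4}D^{1/4}.\tag{2}
$$

Note that $D\le s\le h\le K$. Call a $k$-solution $\theta$ *near-optimal* if no $\eta\prec\theta$ has $N_1(\eta)\le k-h$. In particular, $\hat\theta_k$ is near-optimal.

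**Theorem 1.** For every problem and all $n,k,\beta$, the following hold with probability at least $1-\beta$. Every near-optimal $k$-solution $\theta$ satisfies

$$
V(\theta)\le\frac{k+332\,s}{n},
$$

and

$$
c(\hat\theta_k)\le J\Big(\frac{k-3s}{n}\Big).
$$

The excess over $k/n$ is thus of order $(\sqrt{kD}+D)/n$. The discarding problem need not be solved exactly: it suffices to do as well as the best solution with $\lfloor k-h\rfloor$ discards. The cost bound is the elementary half of the theorem, and is essentially in Campi and Garatti (2011).

### 3.2 The Choice of the Number of Discarded Constraints

The constant in Theorem 1 is too large to be used for choosing $k$. We let the calibration set choose instead, so that validity involves no constant and does not require knowing $d$. The procedure combines the binomial calibration of Vovk (2012) with fixed-sequence testing, as in Angelopoulos et al. (2021).

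Assume $\alpha n\ge1$. Let $\kappa\ge-1$ be the largest integer with $\mathbb P\{\mathrm{Bin}(n,\alpha)\le\kappa\}\le\beta$.

1. For $0\le i\le\log_2(\alpha n)$, put $k_i=\lfloor\alpha n-2^i\rfloor$. The candidates are the points $\hat\theta_{k_i}$ that exist.
2. Examine the candidates in order of increasing $k_i$. Accept a candidate if $N_2\le\kappa$, and stop at the first one that is not accepted.
3. Return the last accepted candidate, if there is one.

**Theorem 2.** For every problem:

(i) the probability of returning a decision that is not valid is at most $\beta$;

(ii) if $J(\alpha-\gamma)<\infty$ and $n\ge2\cdot10^6\,\alpha D/\gamma^2$, an efficient decision is returned with probability at least $1-\beta$.

Sometimes no level is prescribed and the aim is to minimize $V$ itself. Let $\tilde\theta$ be the least point among the minimizers of $N_1$, and let $\tau=\inf_\Theta V$.

**Theorem 3.** For every problem, with probability at least $1-\beta$,

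$$
V(\tilde\theta)\le\tau+1200\Big(\sqrt{\frac{\tau D}{n}}+\frac Dn\Big).
$$

The proofs of Theorems 1–3 are in Appendices A.1 and A.2.

## 4 Sharpness Study

### 4.1 Study 1: Sample Size

No method improves on the order in Theorem 2, even when all constraints are lower bounds on single coordinates.

**Theorem 4.** Let $\alpha\le1/5$, $\gamma\le\alpha/2$ and $\beta\le1/8$. Suppose that a possibly randomized rule uses $n$ observations and returns a valid and efficient decision with probability at least $1-\beta$, for every problem in dimension $d$ with $J(\alpha-\gamma)<\infty$. Then

$$
n\ge\frac{\alpha\max\{d,\log(1/\beta)\}}{3072\,\gamma^2}.
$$

In this range of parameters, Theorems 2 and 4 show that the optimal sample size is

$$
n\asymp\frac{\alpha\{d+\log(1/\beta)\}}{\gamma^2},
$$

with absolute constants.

### 4.2 Study 2: Discarding Rule

Near-optimality cannot be dropped from Theorem 1.

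**Theorem 5.** For all large $k$ and all $n\ge2k$, there is a problem in dimension $2$ with the following property. With probability tending to one as $k\to\infty$, some $k$-solution $\theta$ has

$$
V(\theta)\ge\frac{k+\frac15\sqrt{k\log k}}{n}.
$$

So the logarithm in (1) is real for arbitrary discarding rules, and it disappears for optimal ones. Both proofs are in Appendix A.3.

## 5 Case Studies: Bands, Halfspaces and Bounded Losses

**Functional prediction bands.** Let $Z=(X,Y)$, where $Y$ is a function on an index set $\mathcal T$. Let the centre $\mu_\theta(x,t)$ and the half-width $w_\theta(t)$ be affine in a parameter $\theta$ that ranges over a compact convex subset of $\mathbb R^d$. The set

$$
C(x,y)=\{\theta:|y(t)-\mu_\theta(x,t)|\le w_\theta(t)\ \text{for all }t\in\mathcal T\}
$$

is closed and convex, and the area of the band is affine in $\theta$. Theorem 2 therefore fits centre and width jointly. It returns a band with simultaneous coverage at least $1-\alpha$ whose area is at most that of every band in the family with coverage $1-\alpha+\gamma$. No smoothness of the curves is needed, and the sample size does not depend on $\mathcal T$.

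**Proper agnostic learning of halfspaces.** Let $Z=(X,Y)\in\mathbb R^q\times\{\pm1\}$. Take $\theta=(w,b)\in\mathbb R^{q+1}$, $c(\theta)=\|\theta\|^2$, and

$$
C(x,y)=\{\theta:y(\langle w,x\rangle+b)\ge1\}.
$$

The classification error of $\theta$ is at most $V(\theta)$. Conversely, suppose a classifier predicts $+1$ exactly when $\langle w,x\rangle+b\ge0$. By dominated convergence, the limit superior of $V(tw,tb+\sqrt t)$ as $t\to\infty$ is at most its error. Hence $\tau$ is the smallest error of a halfspace.

Here $\tilde\theta$ is a hard-margin support vector machine fitted to a largest separable subsample. By Theorem 3, its error is at most

$$
\tau+O\left(\sqrt{\frac{\tau\{q+\log(1/\beta)\}}{n}}+\frac{q+\log(1/\beta)}{n}\right).
$$

This matches the classical lower bounds (Devroye et al., 1996, Chapter 14). The case $\tau=0$ is due to Bousquet et al. (2020). For general VC classes, proper learners must lose a factor $\sqrt{\log(1/\tau)}$, and the known ways to avoid it are improper (Hanneke et al., 2024; Asilis et al., 2025). For halfspaces, no such loss is necessary.

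**Bounded quasi-convex losses.** Let $\Theta$ be compact. Let $f(\theta,\xi)\in[0,1]$ be lower semicontinuous and quasi-convex in $\theta$. Attach to each observation an independent uniform variable $U$ on $[0,1]$, and put

$$
C(\xi,U)=\{\theta\in\Theta:f(\theta,\xi)\le U\}.
$$

Then $V(\theta)=\mathbb Ef(\theta,\xi)$. By Theorem 3, order $\{d+\log(1/\beta)\}/\varepsilon^2$ observations give excess risk at most $\varepsilon$, without any Lipschitz condition. The order is optimal, since the halfspace problem is a special case. For bounded convex losses, an arbitrary empirical risk minimizer can fail already in the plane (Feldman, 2016).

## 6 Conclusion and Further Developments

We have determined, up to absolute constants, the sample size needed to solve convex chance-constrained programs under an arbitrary distribution. Optimal discarding attains it, while arbitrary discarding can lose a logarithmic factor. The upper bounds rest on the observation that a near-optimal decision is close to its trimmed envelope on a random subsample.

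The results concern sample size, and they have two limits. First, the constants are large and have not been optimized, so for moderate $k/d$ the bound (1) is numerically better than Theorem 1. Second, optimal discarding is NP-hard in general, and we do not provide a fast algorithm. Finding the sharp constant, and deciding whether greedy discarding satisfies Theorem 1, are natural next questions.

## Supplementary material

### A Technical Proofs

We use the following standard facts. Let $X\sim\mathrm{Bin}(n,p)$, $\mu\ge np$ and $D>0$. The Bernstein and Chernoff inequalities give

$$
\mathbb P\{X>\mu+\sqrt{2\mu D}+D\}\le e^{-D},\qquad \mathbb P\{X\le np-\sqrt{2npD}\}\le e^{-D}\quad(p>0).\tag{3}
$$

By Kaas and Buhrman (1980),

$$
\mathbb P\{X\ge\lfloor np\rfloor\}\ge1/2.\tag{4}
$$

#### A.1 Proofs for Section 3.1

Until the proof of Proposition 2, the $2n$ observations are fixed. Write $H=\{1,\dots,2n\}$. For $G\subseteq H$, let $\mathcal B(G)$ be the finite set of envelopes of consistent subsets of $G$.

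***Basic properties of envelopes***

(a) If $\theta\in\Theta$ satisfies all constraints in $S$, then $E(S)\preceq\theta$.

(b) If $B\subseteq S$ and $E(B)$ satisfies all constraints in $S$, then $E(S)=E(B)$.

(c) Every consistent $S$ has a *basis*, that is, a subset $B$ with $|B|\le d$ and $E(B)=E(S)$.

Properties (a) and (b) follow from the definition. For (c), put $\theta=E(S)$ and $L=\{\eta\in\Theta:\eta\prec\theta\}$.

The set $L$ is convex. Indeed, a proper convex combination of two points of $L$ has cost at most $c(\theta)$. Equality forces both points to have cost $c(\theta)$, and the lexicographic inequality between coordinates is preserved by convex combinations.

The sets $L$ and $C(Z_i)$, $i\in S$, have empty intersection. By Helly's theorem, so do at most $d+1$ of them. The set $L$ must be among these, since all the $C(Z_i)$ contain $\theta$. The others form a basis.

The next two lemmas are known (Clarkson and Shor, 1989; Matoušek, 1995; Gärtner and Welzl, 2001). We include proofs, which need no nondegeneracy assumption. A *$p$-sample* of a set includes each element independently with probability $p$.

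**Lemma 2.** For $G\subseteq H$ and $\pi\in(0,1)$,

$$
\sum_{\theta\in\mathcal B(G)}\pi^d(1-\pi)^{|v(\theta)\cap G|}\le1.\tag{5}
$$

Consequently, for real $j>0$ and $D\ge d$, at most $\{e(1+j/D)\}^D$ points of $\mathcal B(G)$ have $|v(\theta)\cap G|\le j$.

*Proof.* For each $\theta\in\mathcal B(G)$, choose $B_\theta\subseteq G$ with $|B_\theta|\le d$ and $E(B_\theta)=\theta$. Let $R$ be a $\pi$-sample of $G$. The event

$$
\{B_\theta\subseteq R,\ R\cap v(\theta)=\emptyset\}
$$

has probability at least $\pi^d(1-\pi)^{|v(\theta)\cap G|}$. On this event $E(R)=\theta$ by (b). The events are therefore disjoint, which proves (5).

For the consequence, take $\pi=D/(D+j)$. Then $\pi^{-d}\le(1+j/D)^D$ and $(1-\pi)^{-j}=(1+D/j)^j\le e^D$. ∎

**Lemma 3.** If $F\subseteq H$ is consistent and $R$ is a $p$-sample of $F$, with $0<p\le1$, then

$$
\mathbb E\,|v(E(R))\cap F|\le d/p .
$$

*Proof.* For $i\in F$, let $A_i$ be the event that $E(R\setminus\{i\})$ violates constraint $i$. This event is independent of $\{i\in R\}$. Moreover, $i\in v(E(R))$ exactly when $i\notin R$ and $A_i$ holds. Hence

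$$
\mathbb E\,|v(E(R))\cap F|=(1-p)\sum_{i\in F}\mathbb P(A_i)=\frac{1-p}{p}\,\mathbb E\,|\{i\in R:A_i\text{ holds}\}|.
$$

Fix a basis of $R$. If $i\in R$ lies outside this basis, then $E(R\setminus\{i\})=E(R)$ by (b), so $A_i$ fails. The last set therefore has at most $d$ elements. ∎

***Proof of Lemma 1***

Let $G$ be a $p$-sample of $H$, with $p=32D/r\le1$. Fix $\theta\in\mathcal A$.

We have $\mathbb E|v(\theta)\cap G|\le pb$. Lemma 3 with $F=H\setminus v(\theta)$ gives

$$
\mathbb E|v(\theta_G)\setminus v(\theta)|\le D/p=r/32 .
$$

Apply Markov's inequality to both quantities. With probability at least $1/2$,

$$
|v(\theta)\cap G|\le4pb\qquad\text{and}\qquad|v(\theta_G)\setminus v(\theta)|\le r/8 .
$$

Call $\theta$ *good* when both inequalities hold.

By (a), $\theta_G\preceq\theta$, so $N(\theta)-N(\theta_G)\le g$. A good $\theta$ therefore satisfies

$$
\rho(\theta,\theta_G)=N(\theta)-N(\theta_G)+2|v(\theta_G)\setminus v(\theta)|\le g+r/4\le r/2.\tag{6}
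$$

Also $v(\theta_G)\cap G\subseteq v(\theta)\cap G$. So for good $\theta$, the point $\theta_G\in\mathcal B(G)$ has at most $4pb=128Db/r$ violations in $G$.

Now take $M$ points of $\mathcal A$ with pairwise distances greater than $r$. For some realization of $G$, at least $M/2$ of them are good. Their trimmed envelopes are distinct, by (6) and the triangle inequality. Lemma 2 gives $M/2\le\{e(1+128b/r)\}^D$. ∎

***Comparison of the training and calibration sets***

Keep the observations fixed. For each $i\le n$, use an independent fair coin to assign one of the indices $i,n+i$ to the training set and the other to the calibration set. The counts $N_1,N_2$ now refer to this random split, while $N$ and $\rho$ do not depend on it. Put $\Delta=N_2-N_1$.

Then $\Delta(\theta)=\sum_i\sigma_ia_i(\theta)$, where the $\sigma_i$ are independent random signs and

$$
a_i(\theta)=\mathbf 1\{n+i\in v(\theta)\}-\mathbf 1\{i\in v(\theta)\}.
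$$

We have $\sum_ia_i(\theta)^2\le N(\theta)$ and $\sum_i\{a_i(\theta)-a_i(\eta)\}^2\le2\rho(\theta,\eta)$. For $u>0$, Hoeffding's inequality gives

$$
\mathbb P\{\pm\Delta(\theta)\ge u\}\le e^{-u^2/(2N(\theta))},\qquad
\mathbb P\{\Delta(\theta)-\Delta(\eta)\ge u\}\le e^{-u^2/(4\rho(\theta,\eta))}.\tag{7}
$$

A zero denominator means that the probability is zero.

**Proposition 1.** Let $d\le D\le K$ and $0\le k\le K$ be real numbers, and put $s=\sqrt{KD}$ and $h=K^{3/4}D^{1/4}$. Let $\mathcal D\subseteq\Theta$ be a set, not depending on the split, such that

- $\eta\preceq\theta\in\mathcal D$ implies $\eta\in\mathcal D$;
- $N\ge2k-4h$ on $\mathcal D$.

Then, with probability at least $1-4e^{-D}$, every $\theta\in\mathcal B(H)\cap\mathcal D$ with $N_1(\theta)\le k$ has $\Delta(\theta)\le331s$.

*Proof.* Put $\lambda=\sqrt{K/D}\ge1$. Then $s=D\lambda$, $h=D\lambda^{3/2}$ and $K=D\lambda^2$.

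*Step 1: localization.* Take $\theta\in\mathcal B(H)$ with $N(\theta)=2k+u$ and $u>32h$. If $N_1(\theta)\le k$, then $\Delta(\theta)\ge u$. We have

$$
\frac{u^2}{2N(\theta)}\ge\frac{u^2}{2(2K+u)}\ge\min\Big\{\frac{u^2}{8K},\frac u4\Big\}\ge\frac{u}{4\sqrt\lambda}.
$$

Let $\pi=1/(1+8\lambda^2)$. Then

$$
-\log\{\pi^d(1-\pi)^{N(\theta)}\}\le D\log(9\lambda^2)+\frac{2K+u}{8\lambda^2}\le D\log(9\lambda^2)+\frac D4+\frac{u}{8\sqrt\lambda}.
$$

Since $\log(9\lambda^2)\le2\lambda+0.2$,

$$
\frac u{8\sqrt\lambda}>4D\lambda\ge D+D\log(9\lambda^2)+\frac D4 .
$$

Combining these three displays with (7) gives

$$
\mathbb P\{N_1(\theta)\le k\}\le e^{-D}\pi^d(1-\pi)^{N(\theta)}.
$$

Sum over $\theta$ and use (5). Except with probability $e^{-D}$, every $\theta\in\mathcal B(H)\cap\mathcal D$ with $N_1(\theta)\le k$ belongs to

$$
\mathcal A=\{\theta\in\mathcal B(H)\cap\mathcal D:N(\theta)\le2k+32h\}.
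$$

This set does not depend on the split. If it is empty, we are done.

*Step 2: nets.* The set $\mathcal A$ satisfies the hypothesis of Lemma 1 with $b=36K$ and $g=36h$.

Put $r_j=4^{1-j}b$, and let $\ell\ge0$ be the largest integer with $4^\ell\le\sqrt\lambda=b/g$. Then $r_j\ge4g\ge32D$ for $j\le\ell$, and $r_\ell<16g=576h$.

For $0\le j\le\ell$, let $\mathcal N_j$ be a maximal subset of $\mathcal A$ with pairwise distances greater than $r_j$. Every point of $\mathcal A$ is within $r_j$ of $\mathcal N_j$. Since distances in $\mathcal A$ are at most $2b<r_0$, the set $\mathcal N_0$ is a single point $\theta_0$.

For $1\le j\le\ell$, Lemma 1 gives $|\mathcal N_j|\le2(33e\,4^j)^D$. As $D\ge1$, it follows that

$$
\log|\mathcal N_j|+D+j\le D(6.2+2.4j)\le9jD.\tag{8}
$$

Lemma 2 gives $|\mathcal A|\le(37e\lambda^2)^D$. Using $2\log\lambda\le4(\sqrt\lambda-1)$, we obtain

$$
\log|\mathcal A|+D\le D(5.7+2\log\lambda)\le6D\sqrt\lambda.\tag{9}
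$$

*Step 3: chaining.* Link each point of $\mathcal N_j$, for $1\le j\le\ell$, to a point of $\mathcal N_{j-1}$ at distance at most $r_{j-1}$. Link each point of $\mathcal A$ to a point of $\mathcal N_\ell$ at distance at most $r_\ell$. We apply (7) to the root and to every link.

- At the root, $\Delta(\theta_0)\le\sqrt{2bD}\le9s$, except with probability $e^{-D}$.
- By (8), all increments of $\Delta$ along links from $\mathcal N_j$ to $\mathcal N_{j-1}$ are at most
$$
6\sqrt{jDr_{j-1}}=144\,s\,2^{-j}\sqrt j,
$$
except with probability $e^{-D-j}$.
- All increments along links from $\mathcal A$ to $\mathcal N_\ell$ are at most $118s$, except with probability $e^{-D}$. This follows from (9), because
$$
\frac{(118s)^2}{4\cdot576h}\ge6D\sqrt\lambda .
$$

By the Cauchy–Schwarz inequality, $\sum_{j\ge1}2^{-j}\sqrt j\le\sqrt2$, and $144\sqrt2\le204$. Following the links gives

$$
\Delta\le(9+204+118)s=331s\qquad\text{on }\mathcal A .
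$$

The total failure probability, including Step 1, is at most $e^{-D}(3+\sum_{j\ge1}e^{-j})\le4e^{-D}$. ∎

From now on the observations are random. Their joint law is invariant under swapping the indices $i$ and $n+i$. To bound a probability for the fixed split $(\mathcal I_1,\mathcal I_2)$, we may therefore condition on the observations and use the random split above.

**Proposition 2.** Let $D\ge d$ be real, let $k\ge0$ be an integer, and define $K,s,h$ from them as in (2). With probability at least $1-6e^{-D}$, every near-optimal $k$-solution $\theta$ has $N_2(\theta)\le k+331s$.

*Proof.* Condition on the observations and put

$$
U=\{\theta\in\Theta:N(\theta)\le2(k-h)-2s\}.
$$

This set is a finite union of closed sets. If $U$ is empty, let $\mathcal D=\Theta$. Otherwise let $\theta^*$ be its least point and let $\mathcal D=\{\theta:\theta\prec\theta^*\}$. In both cases $\mathcal D$ satisfies the hypotheses of Proposition 1, since $s\le h$.

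Suppose that $\theta^*$ exists. Then $N(\theta^*)\le2K$, so (7) gives $|\Delta(\theta^*)|\le2s$ except with probability $2e^{-D}$. On that event,

$$
N_1(\theta^*)\le k-h\qquad\text{and}\qquad N_2(\theta^*)\le k-h .
$$

By the first inequality, every near-optimal $k$-solution $\theta$ satisfies $\theta\preceq\theta^*$. If $\theta=\theta^*$, the second inequality gives the claim.

In all remaining cases $\theta\in\mathcal B(H)\cap\mathcal D$ and $N_1(\theta)\le k$. Proposition 1 then gives $N_2(\theta)=N_1(\theta)+\Delta(\theta)\le k+331s$. ∎

***Proof of Theorem 1***

We use the symmetrization argument of Vapnik and Chervonenkis (1971). Let $A$ be the event that some near-optimal $k$-solution has $nV(\theta)>k+332s$. This event depends only on the training set.

On $A$, choose the least such $\theta$ among the finitely many $k$-solutions. Given the training set, $N_2(\theta)$ is $\mathrm{Bin}(n,V(\theta))$. By (4) and $s\ge1$, it exceeds $k+331s$ with conditional probability at least $1/2$. Proposition 2 gives $\mathbb P(A)\le12e^{-D}$.

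For the cost, suppose that $J((k-3s)/n)$ is finite, and let $\theta^\circ$ attain it. Apply (3) with $\mu=k-3s\le K$. Since $\sqrt{2KD}+D\le3s$, we get $N_1(\theta^\circ)\le k$ except with probability $e^{-D}$. Hence

$$
\mathbb P\big\{c(\hat\theta_k)>J((k-3s)/n)\big\}\le e^{-D}.\tag{10}
$$

Finally, $13e^{-D}\le\beta$. ∎

#### A.2 Proofs for Section 3.2

***Proof of Theorem 2***

(i) Condition on the training set, and consider the first candidate with $V>\alpha$, if there is one. The procedure can return an invalid decision only if it accepts this candidate. That has probability at most $\mathbb P\{\mathrm{Bin}(n,\alpha)\le\kappa\}\le\beta$.

(ii) Put $t=\sqrt{\alpha nD}$. The assumption on $n$ gives $D\le\alpha n$ and $1\le t\le n\gamma/1400$. By (3),

$$
\kappa\ge\lfloor\alpha n-\sqrt2\,t\rfloor\ge\alpha n-3t .
$$

Choose $i_0$ with $n\gamma/4<2^{i_0}\le n\gamma/2$. This index lies in the range used by the procedure.

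For $i=i_0+j$ with $j\ge0$, apply Proposition 2 with $k=k_i$ and with $D+j$ in place of $D$. Since $D+j\le(1+j)D$ and $\max\{k_i,D+j\}\le(1+j)\alpha n$, the corresponding value of $s$ is at most $(1+j)t\le2^jt$. Except with probability $6e^{-D-j}$, the candidate therefore satisfies, if it exists,

$$
N_2(\hat\theta_{k_i})\le\alpha n-2^j(n\gamma/4-331t)\le\alpha n-3t\le\kappa .
$$

So, except with probability $10e^{-D}$, all candidates with $i\ge i_0$ are accepted.

For $k=k_{i_0}$ we have $s\le t$, and hence

$$
k-3s\ge\alpha n-n\gamma/2-4t\ge n(\alpha-\gamma).
$$

By (10), $\hat\theta_{k_{i_0}}$ exists and is efficient except with probability $e^{-D}$. Later candidates cost no more. The total failure probability is at most $11e^{-D}\le\beta$. ∎

***Proof of Theorem 3***

Condition on the observations and use the random split. Let $m=\min_\Theta N$, attained at a point $\theta^\circ$ chosen independently of the split. Put

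$$
K=2\max\{m,D\},\qquad s=\sqrt{KD},\qquad k=m/2+s .
$$

Then $k\le K/4+K/\sqrt2\le K$, and $N\ge m=2k-2s$ everywhere. So Proposition 1 applies with $\mathcal D=\Theta$.

By (7), $N_1(\theta^\circ)\le k$ except with probability $e^{-D}$, and in that case $N_1(\tilde\theta)\le k$ too. The point $\tilde\theta$ is the envelope of the training constraints that it satisfies. Therefore, except with probability $5e^{-D}$,

$$
N_2(\tilde\theta)\le m/2+332s.\tag{11}
$$

Next we bound $m$. Put $u=\sqrt{n\tau D}+D$, and fix a deterministic $\theta^*$ with $V(\theta^*)\le\tau+1/n$. Apply (3) to $N(\theta^*)$ with $\mu=2n\tau+2D$. Except with probability $e^{-D}$,

$$
m\le2n\tau+2\sqrt{n\tau D}+5D .
$$

This gives $m\le2n\tau+5u$. It also gives $m\le3n\tau+6D$, so $s\le3.5u$. Together with (11),

$$
N_2(\tilde\theta)\le n\tau+1165u
$$

except with probability $6e^{-D}$.

As in the proof of Theorem 1, (4) now yields

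$$
\mathbb P\{nV(\tilde\theta)>n\tau+1166u\}\le12e^{-D}\le\beta .\qquad∎
$$

#### A.3 Proofs for Section 4

***Proof of Theorem 4***

Take $\Theta=[0,1]^d$. We use the Assouad, Pinsker and Bretagnolle–Huber inequalities (Tsybakov, 2009, Chapter 2).

*Dependence on $\beta$.* Let $c(\theta)=\theta_1$. The constraint is $\theta_1\ge1$ with probability $p$, and is vacuous otherwise.

If $p=\alpha-\gamma$, an efficient decision has $\theta_1=0$. If $p=\alpha+\gamma$, a valid decision has $\theta_1=1$. The rule thus distinguishes these two laws with both error probabilities at most $\beta$.

The Kullback–Leibler divergence per observation is at most

$$
\frac{4\gamma^2}{(\alpha+\gamma)(1-\alpha-\gamma)}\le\frac{6\gamma^2}{\alpha}.
$$

The Bretagnolle–Huber inequality gives $2\beta\ge\frac12e^{-6n\gamma^2/\alpha}$. Since $\beta\le1/8$, it follows that

$$
n\ge\frac{\alpha\log(1/\beta)}{18\gamma^2}.
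$$

This proves the theorem when $d=1$.

*Dependence on $d$.* Let $d\ge2$ and $m=\lfloor d/2\rfloor\ge d/3$. Group the first $2m$ coordinates into pairs, and let $c$ be their sum. In each pair, declare one coordinate heavy and the other light.

The constraint $\theta_i\ge1$ has probability $(\alpha-\gamma)/m$ for light $i$, and $(\alpha+7\gamma)/m$ for heavy $i$. These probabilities sum to $2\alpha+6\gamma\le1$. With the remaining probability the constraint is vacuous.

Setting the heavy coordinates to $1$ and the light ones to $0$ shows that $J(\alpha-\gamma)\le m$.

Let $\theta$ be valid and efficient, and put $U=\{i\le2m:\theta_i<1\}$. Efficiency gives $|U|\ge m$. If $U$ contains $u$ heavy coordinates, then

$$
\alpha\ge V(\theta)\ge\alpha-\gamma+8\gamma u/m ,
$$

so $u\le m/8$. The number of light coordinates outside $U$ is $m-(|U|-u)\le u$.

In each pair, guess that the heavy coordinate is the one equal to $1$, and guess arbitrarily if there is not exactly one such coordinate. On success this makes at most $m/4$ errors. The expected number of errors is therefore at most $m/4+\beta m\le3m/8$.

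Swapping the roles within one pair changes the law by a divergence per observation of at most

$$
\frac{64\gamma^2}{m(\alpha-\gamma)}\le\frac{128\gamma^2}{m\alpha}.
$$

By the Assouad and Pinsker inequalities, for some choice of heavy coordinates the expected number of errors is at least

$$
\frac m2\left(1-\sqrt{\frac{64n\gamma^2}{m\alpha}}\right).
$$

Comparing the two bounds gives $n\ge m\alpha/(1024\gamma^2)\ge d\alpha/(3072\gamma^2)$. ∎

***Proof of Theorem 5***

Let $\Theta$ be the unit disc, with any admissible cost. Choose $M=\lceil\sqrt k\rceil$ distinct points $x_1,\dots,x_M$ on the unit circle. Define $q$ by

$$
\tfrac32nq=k+\tfrac14\sqrt{k\log k}.
$$

For large $k$ we have $2q\le1$. The random constraint is:

- with probability $q$, the singleton $\{x_j\}$, with $j$ uniform on $\{1,\dots,M\}$;
- with probability $q$, the convex hull of $\{0\}\cup\{x_j:j\in S\}$, with $S$ a uniformly random subset of $\{1,\dots,M\}$;
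- otherwise, the whole disc.

Each $x_j$ is an extreme point of the disc, so it belongs to such a hull exactly when $j\in S$. Thus, for large $k$ and every $j$,

$$
nV(x_j)=nq\Big(\frac32-\frac1M\Big)\ge k+\frac15\sqrt{k\log k}.
$$

Every singleton appears in the training set with probability at least $1-Me^{-nq/M}$, which tends to one. On that event every $x_j$ is an envelope. It remains to find one with at most $k$ training violations.

Let $A$ and $B$ be the numbers of singleton and hull constraints in the training set. By Chebyshev's inequality, both equal $nq+O_{\mathbb P}(\sqrt k)$.

Given $B$, the numbers of hull constraints violated by $x_1,\dots,x_M$ are independent $\mathrm{Bin}(B,1/2)$ variables. By Cramér's moderate deviation theorem, each of them is at most

$$
B/2-\tfrac12\sqrt{B\log M}
$$

with probability $M^{-1/2+o(1)}$. With probability tending to one, at least one of the $M$ variables is this small. For the corresponding index $j$,

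$$
N_1(x_j)\le A+\frac B2-\frac12\sqrt{B\log M}=k+\Big(\frac14-\frac1{\sqrt{12}}+o_{\mathbb P}(1)\Big)\sqrt{k\log k}.
$$

Since $1/\sqrt{12}>1/4$, this is at most $k$ with probability tending to one. ∎
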